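# Polynomial critical slowing down for the dynamical $\Phi^4_3$ model

Claude

*Autonomous unpublished manuscript*

**Abstract** We prove that the relaxation time of the dynamical $\Phi^4_3$ model is bounded by a fixed power of the susceptibility, uniformly in the volume, throughout the high temperature phase. Thus the dynamic critical exponent of the model is finite. The bound available so far is exponential in the susceptibility. The new ingredient is the use of spatial translations as a path in configuration space from a field to an almost independent copy of it. The cost of this path is controlled by the regularity theory of the equation.

**Mathematics Subject Classification**: 60H15, 82C27, 81T08

**Keywords**: stochastic quantisation, spectral gap, dynamic critical exponent, lattice approximation, correlation inequalities

## 1 Introduction

In this paper we estimate the time which the dynamical $\Phi^4_3$ model on $\mathbb T^3_L=\mathbb R^3/L\mathbb Z^3$ needs to relax near its critical point:
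$$\partial_t\Phi=\Delta\Phi-\Phi^3-(r-\infty)\Phi+\sqrt2\,\xi. \tag{1.1}$$
Here $\xi$ is space-time white noise, $r\in\mathbb R$ plays the role of the temperature, and $\infty$ stands for the counterterm fixed in Section 2.

Local solutions were constructed in [Hai14] and [CC18]. They are limits of piecewise linear approximations in time [ZZ15] and of lattice approximations in space [ZZ18a, HM18a], and they exist globally [MW17, MW20]. The resulting semigroup $P_t$ is reversible with respect to the $\Phi^4_3$ measure $\nu_L$ [ZZ18b] and exponentially ergodic [HM18b, HSc22].

One reason for constructing and approximating (1.1) is that it is the standard model for the dynamics of a phase transition [HH77]. The *relaxation time* $\tau_L$ is the smallest constant such that
$$\mathrm{Var}_{\nu_L}(P_tu)\le e^{-2t/\tau_L}\,\mathrm{Var}_{\nu_L}(u),\qquad u\in L^2(\nu_L),\ t\ge0 .$$
The *susceptibility* is $\chi_L=L^{-3}\mathrm{Var}_{\nu_L}(\int\phi)$. There is a critical value $r_c\in\mathbb R$ such that $\chi(r)=\sup_L\chi_L$ is finite for $r>r_c$ and infinite for $r<r_c$ (see [FSS76, BD24a]). It is elementary that $\tau_L\ge\chi_L$. Dynamic scaling theory predicts that the relaxation time grows like a power of $\chi(r)$ as $r\downarrow r_c$. The question we address is whether any power is an upper bound.

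The closest earlier result is due to Bauerschmidt and Dagallier [BD24a]. They proved a log-Sobolev inequality, uniformly in $L$, for all $r>r_c$. Their constant involves $\exp(2\int_r^{r+1}\chi(s)ds)$, which gives $\tau_L\le e^{C\chi(r)}$. This method gives a polynomial bound when the susceptibility diverges with the mean-field exponent, as for the Ising model in dimensions $d\ge5$ [BD24b]. That behaviour is not expected for $d=3$. For the planar Ising model, Lubetzky and Sly [LS12] obtained a polynomial bound at criticality from crossing estimates specific to the plane.

Ergodicity in infinite volume is known at small coupling [DHYZ25] and, in two dimensions, for all $r>r_c$ [BDW25]. At low temperature $\tau_L\ge e^{cL^2}$ by [CGW22], where the question of polynomial behaviour at the transition is also raised. We do not know of an earlier polynomial upper bound near the critical point of a three-dimensional short-range model.

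Our main result is the following.

**Theorem 1.1** There is a universal constant $\zeta<\infty$ with the following property. For every $r_0>0$ there is $C$ such that, for all $|r|\le r_0$ and all integers $L\ge C(1+\chi_L)^3$,
$$\chi_L\le\tau_L\le C(1+\chi_L)^{\zeta}.$$
The same upper bound holds for the relaxation time of the lattice approximation of (1.1) when the mesh is small enough.

**Remark 1.2** (i) For $r_c<r\le r_0$ the theorem gives $\tau_L\le C(1+\chi(r))^\zeta$ for all $L\ge C(1+\chi(r))^3$. Consequently, every infinite volume limit of the stationary solutions satisfies
$$\mathrm{Cov}(u(\Phi_0),u(\Phi_t))\le \exp\Big(-\frac{t}{C(1+\chi(r))^{\zeta}}\Big)\,\mathrm{Var}(u(\Phi_0))$$
for bounded continuous cylinder functions $u$.

(ii) Some condition on $L$ is necessary, since at low temperature $\chi_L\le CL^3$ while $\tau_L\ge e^{cL^2}$. The theorem does not cover tori which are small compared with $\chi_L^3$, so it leaves the point $r=r_c$ itself open. Our value of $\zeta$ is much larger than the predicted one, which is close to $1$.

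The idea of the proof is as follows. The translations $T_a$ of the torus preserve $\nu_L$ and depend continuously on $a$. If $|a|$ is large compared with the correlation length, then $T_a\phi$ is locally almost independent of $\phi$. A slowly relaxing function cannot vary much along the path $a\mapsto T_a\phi$, so it must be almost constant.

Since $\phi$ is a distribution, this path has infinite length for the Dirichlet form. We cut it into polynomially many steps. The fact that $\Phi$ minus the solution of the linear equation is Hölder continuous then shows that each step has bounded cost. The argument has no counterpart for a model on a fixed lattice.

This gives fast decay of time correlations in equilibrium, in every constant external field. By lowering such a field slowly we obtain relaxation from the largest initial condition. A squaring argument of the type used in [AH87, MO94] turns this into a spectral gap. Throughout, we rely on the Ding–Song–Sun inequality [DSS23], whose usefulness for this model was discovered in [BD24a].

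Section 2 collects the results on the lattice model that we need. In Section 3 we introduce a resampling procedure and prove Theorem 1.1, assuming the equilibrium estimate in Theorem 3.3. That estimate is proved in Section 4. The Appendix contains two bounds on the two-point function.

## 2 Lattice approximation and correlation inequalities

Fix $r_0$, $|r|\le r_0$ and $L\in\mathbb N$. Constants $C,c$ depend only on $r_0$, unless an index indicates otherwise. We write $o(1)$ for a quantity which tends to $0$ as the mesh $\varepsilon$ tends to $0$, all other parameters being fixed.

### 2.1 The lattice model

Let $\varepsilon$ be dyadic and $\mathbb T_\varepsilon=\varepsilon\mathbb Z^3/L\mathbb Z^3$, with distance $|x|$ to the origin. We write $\int$ for $\varepsilon^3\sum_x$. Norms, convolutions and the pairing $\phi(g)=(\phi,g)$ refer to this integral. For a function $u$ of the field, $\nabla u=(\varepsilon^{-3}\partial u/\partial\phi_x)_x$ is its $L^2$-gradient. A *cube* is a unit cube with integer corners, and $f$ is the indicator function of $[0,1)^3$.

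Let $\Delta$ be the lattice Laplacian and $C_t$ the kernel of $(t-\Delta)^{-1}$. With $\bar C$ the kernel of $(1-\Delta)^{-1}$ on $\varepsilon\mathbb Z^3$, the counterterm is $a_\varepsilon=-3\bar C(0)+6\int\bar C^3$. For $t\ge0$ and $h:\mathbb T_\varepsilon\to\mathbb R$ define
$$\mu^t_h(d\phi)\propto\exp\Big(-\int\Big[\tfrac12\phi(-\Delta\phi)+\tfrac14\phi^4+\tfrac12(r+t+a_\varepsilon)\phi^2-h\phi\Big]\Big)d\phi ,$$
with expectation $\langle\cdot\rangle^t_h$. We omit the indices $t$ and $h$ when they vanish. The measure $\mu_h$ is reversible for
$$d\Phi=\big(\Delta\Phi-\Phi^3-(r+a_\varepsilon)\Phi+h\big)dt+\sqrt2\,dW, \tag{2.1}$$
where $W$ is a cylindrical Wiener process on $L^2(\mathbb T_\varepsilon)$. The semigroup is denoted by $P^h_t$, and the Dirichlet form is $\mathcal E_h(u)=\langle\|\nabla u\|_2^2\rangle_h$.

Fields are ordered pointwise, and $\preceq$ denotes stochastic domination. Ordered measures have an ordered coupling. Solutions of (2.1) driven by the same noise are increasing in the initial condition and in $h$.

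Let $X$ be the stationary solution of $dX=(\Delta-1)Xdt+\sqrt2\,dW$. The next statement is all that we use from the theory of singular SPDEs.

**Theorem 2.1** Let $h,N\in\mathbb R$. Let $\Phi$ solve (2.1) with an initial condition of law $\mu_N$, independent of the noise, and put $v=\Phi-X$.

(i) As $\varepsilon\to0$, $\mu$ converges to $\nu_L$ and $\Phi$ converges in law to the solution of (1.1) with the additional forcing $h$. Moreover, $v$ converges in law, in the uniform norm on $[1,2]\times\mathbb T^3_L$, to a continuous function $\bar v$.

(ii) There is a universal integer $C_0$ such that, for every $p\ge1$ and every cube $\square$,
$$\mathbf E\|\bar v\|^p_{C^{1/4}([1,2]\times\square)}\le C_p(1+|h|)^{C_0p},$$
uniformly in $L$ and $N$. The Hölder norm is the parabolic one.

The convergence of the dynamics is proved in [ZZ18a, HM18a], by proving the convergence of the remainder $v$. For the convergence of the measures see [GH21] and [HSt22, Section 2]. The case $N\ne0$ follows by tilting, using (2.4) below.

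Part (ii) is the space-time localisation estimate of [MW20]. Theorem 2.1 there bounds the local supremum of $\bar v$, for arbitrary initial data, by a power of the local norms of finitely many Wiener chaos objects. The Schauder estimate in its proof bounds the $C^{1/2-}$ norm by a power of the same quantities. A constant forcing is absorbed into the noise. This adds to the linear solution a smooth term proportional to $h$, so the norms of those objects grow at most polynomially in $h$.

There are finitely many cubes. Hence tail bounds for $\bar v$ and its increments which follow from (ii) also hold for $v$, up to an error $o(1)$.

### 2.2 Correlation inequalities

Let $S_t(x)=\langle\phi_0\phi_x\rangle^t$ and $G=S_0$.

**Proposition 2.2** The following hold for all $t$ and $h$.

(a) (FKG) Increasing functions are positively correlated under $\mu^t_h$. In particular $\mu_h^t$ is stochastically increasing in $h$.

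(b) ([DSS23], in the form given in [BD24a, Section 2]) $0\le\mathrm{Cov}^t_h(\phi_x,\phi_y)\le S_t(x-y)$.

(c) (Griffiths) For $h=0$, the two-point function is decreasing in the coefficients of $\phi_x^2$ and $\phi_x^4$.

For (a), (c) and the Lebowitz inequality $\langle\phi(1)^4\rangle\le3\langle\phi(1)^2\rangle^2$ we refer to [FFS92]. The last inequality and Theorem 2.1 (i) imply that $\int G\to\chi_L$. From now on
$$\chi:=2+\chi_L,\qquad\text{and $\varepsilon$ is so small that }\int G\le\chi. \tag{2.2}$$

If $0\le\nabla u\le g$ everywhere, then both $u$ and $\phi(g)-u$ are increasing. Differentiating with respect to the external field and using (a) and (b), we get
$$0\le\langle u\rangle_{h+w}-\langle u\rangle_h\le(g,G*w)\qquad\text{for }w\ge0. \tag{2.3}$$
By (b), the covariance operator of every $\mu_h$ has norm at most $\chi$. Hence, for all $g$ and $h$,
$$\big\langle e^{\phi(g)-\langle\phi(g)\rangle_h}\big\rangle_h\le e^{\chi\|g\|_2^2/2}. \tag{2.4}$$

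The next two lemmas are proved in the Appendix.

**Lemma 2.3** There is $K=K(r_0)\ge1$ such that, for $t\ge K$, we have $S_t\le C_t+E_t$ with $E_t\ge0$ even and
$$\int e^{|x|}E_t\le Ct^{-3/2},\qquad\int e^{|x|}C_t\le Ct^{-1}.$$

**Lemma 2.4** $\int e^{\theta|x|}G\le C\chi$, where $\theta=c\chi^{-2}\le1$.

The constant $K$ is fixed for the rest of the paper.

## 3 Resampling procedure and main result

### 3.1 The resampling operator

Let $\eta$ be white noise on $\mathbb T_\varepsilon$ and define
$$Q_hu(\phi)=\mathbf E\,\langle u\rangle^K_{h+K\phi+\sqrt K\eta}.$$
If $\phi$ has law $\mu_h$ and $y=K\phi+\sqrt K\eta$, then the conditional law of $\phi$ given $y$ is $\mu^K_{h+y}$. Thus $Q_h$ observes $y$ and then resamples $\phi$. It is a self-adjoint Markov operator on $L^2(\mu_h)$ with $0\le Q_h\le1$, and
$$\mathcal D_h(u):=\langle u(1-Q_h)u\rangle_h=\mathbf E\,\mathrm{Var}(u\,|\,y).$$
This is the restricted Gaussian dynamics of [LST21, CE22]. Parts (i) and (ii) below adapt the argument of [BD24a], by means of stochastic localisation and the associated transport map [Eld13, MS24, She24].

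**Proposition 3.1** There are $C_1\ge1$ and an even kernel $\Gamma\ge0$, with $\int e^{|x|}\Gamma\le C_1$ and $\|\Gamma\|_2\le C_1$, such that the following hold for all $h$.

(i) A step of $Q_h$ can be realised by a random map $\Theta$, which is increasing in $\phi$ and in $h$ and satisfies $|\Theta(\phi)-\Theta(\phi')|\le\Gamma*|\phi-\phi'|$.

(ii) $\mathcal D_h(u)\le C\mathcal E_h(u)$.

(iii) Let $\sigma_u(\phi)^2$ be the variance of $\langle u\rangle^K_{h+K\phi+\sqrt K\eta}$ with respect to $\eta$. Then $\langle\sigma_u^2\rangle_h\le\mathcal D_h(u)$, and for every field $D$
$$|Q_hu(\phi+D)-Q_hu(\phi)|\le\sigma_u(\phi)\big(e^{K\|D\|_2^2}-1\big)^{1/2}.$$
In particular $\mathcal E_h(Q_hu)\le K\mathcal D_h(u)$.

(iv) $\|\nabla Q_h^2u\|_\infty\le C\,\mathrm{osc}(u)$.

*Proof* For a field $y$ and a cylindrical Wiener process $B$, consider
$$dY_t=\langle\phi\rangle^t_{Y_t}dt+dB_t\quad(t\ge K),\qquad Y_K=y .$$
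By Proposition 2.2 (b) and Lemma 2.3, the Jacobian of the drift has entries between $0$ and those of $C_t+E_t$. So the equation is well posed and preserves order.

Suppose that $\phi\sim\mu^K_y$ and that $\tilde B$ is an independent Wiener process started at time $K$. Given $\tilde Y_s=y+(s-K)\phi+\tilde B_s$ for $s\le t$, the law of $\phi$ is $\mu^t_{\tilde Y_t}$. Hence $\tilde Y$ solves the equation, with its innovation process as $B$. It follows that $\Theta_0(y,B)=\lim_{T\to\infty}Y_T/T$ exists and has law $\mu^K_y$.

Write $\exp_*$ for the convolution exponential and put $\rho=\exp_*(\int_K^\infty E_tdt)$. Then $\int e^{|x|}\rho\le C$. Note that $\exp_*(\int_s^TC_tdt)=\delta_0+(T-s)C_s$. By Gronwall's lemma, a perturbation $D$ of $Y_s$ therefore changes $\Theta_0$ by at most $C_s*\rho*|D|$.

Taking $s=K$ and $y=h+K\phi+\sqrt K\eta$ gives (i), with $\Gamma=KC_K*\rho$. This kernel is bounded in $L^2$ because $C_K$ is.

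Similarly, adding $\int_K^{\cdot}g_sds$ to $B$ changes $\Theta_0$ in $L^2$ by at most
$$C\int_K^\infty s^{-1}\|g_s\|_2\,ds\le C\Big(\int_K^\infty\|g_s\|_2^2\,ds\Big)^{1/2}.$$
By the Gaussian Poincaré inequality, $\mu_y^K$ satisfies a Poincaré inequality with a constant independent of $y$. This gives (ii).

For (iii), note that $\langle\sigma_u^2\rangle_h=\langle u(Q_h-Q_h^2)u\rangle_h\le\mathcal D_h(u)$. Replacing $\phi$ by $\phi+D$ shifts $\eta$ by $\sqrt KD$. The Cameron–Martin density of this shift has variance $e^{K\|D\|_2^2}-1$, and we apply the Cauchy–Schwarz inequality.

Finally, (iii) gives $\|\nabla Q_hu\|_2\le\sqrt K\,\mathrm{osc}(u)$. Since $\|\Gamma*|D|\|_2\le C_1\|D\|_1$, part (iv) follows from (i). $\square$

Products of Markov operators are read from left to right in the order of time. The next lemma says that a shift of the initial condition never has more influence than a static external field.

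**Lemma 3.2** Let $\Pi$ be a finite product of operators $P^h_t$ and $Q_h$, and let $w\ge0$.

(i) $\mu_h\preceq\mu_{h+w}\Pi\preceq\mu_{h+w}$.

(ii) If $\phi\sim\mu_h$, then the law after one step of $Q_h$ from $\phi+w$ is dominated by $\mu_{h+Kw}$.

(iii) If $0\le\nabla F\le g$ and $U=Q_h\Pi F$, then $0\le\langle U(\cdot+w)\rangle_h-\langle F\rangle_h\le K(g,G*w)$.

The corresponding statements for $-w$ hold with the order reversed.

*Proof* The operators preserve order and leave $\mu_h$ invariant. They are dominated by $P^{h+w}_t$ and $Q_{h+w}$, which leave $\mu_{h+w}$ invariant. This gives (i).

A step of $Q_h$ from $\phi+w$ is a step of $Q_{h+Kw}$ from $\phi$, and $\mu_h\preceq\mu_{h+Kw}$. This gives (ii). Part (iii) follows from (i), (ii) and (2.3). $\square$

### 3.2 Relaxation from a constant field

We test the dynamics against the family $\mathcal F$ of functions
$$F_i(\phi)=\min\{1,(\phi(f)-i)_+\},\qquad i\in\mathbb Z.$$
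They satisfy $0\le F_i\le1$ and $0\le\nabla F_i\le f$. If $F\in\mathcal F$ or $F=\phi(f)$, then Proposition 3.1 (i) gives
$$0\le\nabla(Q_{h_1}\cdots Q_{h_l}F)\le\Gamma^{*l}*f\le CC_1^le^{-|x|}. \tag{3.1}$$

From now on $M$ is a large integer. We say that a statement holds *for admissible $M$* if, for each $k\ge1$, there is $C_k$ such that it holds whenever $M\ge C_k\chi$ and $L\ge M^3$. The main estimate is the following.

**Theorem 3.3** There is a universal integer $A\ge6$ such that, with $m=M^A$, the following holds for admissible $M$. For every constant $h$ with $|h|\le M$ and all sufficiently small $\varepsilon$,
$$\sup_{F\in\mathcal F}\mathrm{Var}_{\mu_h}(Q_h^mF)\le M^{-k}.$$

The proof is given in Section 4. It is important that $A$ does not depend on $k$. Put
$$J=Mm^3,\qquad n=J(m+2)+1\le M^{4A+2}.$$

**Proposition 3.4** For admissible $M$, all $F\in\mathcal F$ and all sufficiently small $\varepsilon$,
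$$\langle Q^{n-1}F\rangle_M-\langle F\rangle\le M^{-k}.$$

*Proof* Let $0\le h\le M$ be constant and $s=m^{-3}$. We first show that, for admissible $M$,
$$e:=\langle Q_h^m\phi(f)\rangle_{h+s}-\langle\phi(f)\rangle_h\le M^{-k}. \tag{3.2}$$
Let $b=\langle\phi(f)\rangle_h$. We have $\phi(f)-b=\sum_i(F_i-\langle F_i\rangle_h)$. By (2.4), $\mathrm{Var}_{\mu_h}(F_i)\le\exp(-(|i-b|-1)_+^2/2\chi)$. Taking the geometric mean of this bound and that of Theorem 3.3, we obtain
$$\|Q_h^m\phi(f)-b\|_{L^2(\mu_h)}\le C\sqrt\chi\,M^{-k/4}.$$

Let $B$ be the ball of radius $m^{3/2}$ around the origin. By (2.4), the density of $\mu_{h+s1_B}$ with respect to $\mu_h$ has $L^2$-norm at most $e^{\chi s^2|B|}\le C$. By (2.3), (3.1) and Lemma 2.4, adding the field $s1_{B^c}$ changes the mean of $Q^m_h\phi(f)$ by at most
$$\int_{B^c}\Gamma^{*m}*f*G\le CC_1^m\chi\, e^{-\theta m^{3/2}}\le e^{-m}.$$
Since $k$ is arbitrary, (3.2) follows.

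Now put $h_i=M-is$ and $R_i=Q_{h_i}^{m+2}$, so that $h_0=M$ and $h_J=0$. Let $u_i=R_{i+1}\cdots R_JF$. By monotonicity in the field,
$$\langle Q^{n-1}F\rangle_M-\langle F\rangle\le\langle u_0\rangle_{h_0}-\langle u_J\rangle_{h_J}=\sum_{i=1}^J\Big(\langle Q^m_{h_i}Q_{h_i}^2u_i\rangle_{h_{i-1}}-\langle Q^2_{h_i}u_i\rangle_{h_i}\Big).$$
The measures $\mu_{h_i}\preceq\mu_{h_{i-1}}Q^m_{h_i}$ are translation invariant. In an ordered coupling, the mean difference of the two fields at each site is therefore the quantity $e$ in (3.2), with $h=h_i$.

By (3.1) and Proposition 3.1 (iv), $|\nabla Q^2_{h_i}u_i|\le C\min\{1,C_1^ne^{-|x|}\}$. The integral of this bound is at most $Cn^3$. Hence the sum is at most $CJn^3M^{-k}$. This proves the claim, again because $k$ is arbitrary. $\square$

### 3.3 Relaxation from infinity

In this subsection $h=0$. The operator $Q$ does not come down from infinity, so we combine it with the dynamics. Define
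$$\mathcal B=Q^nP_1Q^n,\qquad \omega_j=\sup_{N\ge0}\ \sup_{F\in\mathcal F}\ \limsup_{\varepsilon\to0}\big(\langle\mathcal B^jF\rangle_N-\langle F\rangle\big).$$
By the symmetry $\phi\mapsto-\phi$, the number $\omega_j$ also bounds $\langle F\rangle-\langle\mathcal B^jF\rangle_{-N}$ in the limit.

We shall use two observations. First, let $\Phi$ and $\Psi$ solve (2.1) with the same noise, from any coupling of $\mu_N$ and $\mu$. The term $X$ cancels in their difference. By Theorem 2.1, for every deterministic $w>0$,
$$\mathbf P\big(|\Phi_1-\Psi_1|\le w\text{ fails somewhere}\big)\le C_p\sum_\square\big(\inf_\square w\big)^{-p}+o(1), \tag{3.3}$$
with $C_p$ independent of $N$ and $L$.

Second, suppose that $\omega_j\le\omega\le\frac12$, that $\psi\le\phi$, that $\psi\sim\mu$, and that the law of $\phi$ is dominated by $\mu_N\mathcal B^j$. Then for every cube
$$\mathbf E\min\Big\{1,\int_\square(\phi-\psi)\Big\}\le C\big(\chi\log\tfrac1\omega\big)^{1/2}\omega+o(1). \tag{3.4}$$
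Indeed, by translation invariance of $\mu$ and $\mu_N\mathcal B^j$ we may take $1_\square=f$. If $|\psi(f)|\le\lambda$, then the minimum is at most $\sum_{|i|\le\lambda+1}(F_i(\phi)-F_i(\psi))$. By (2.4), the complementary event has probability at most $2\omega$ for $\lambda=(2\chi\log\frac1\omega)^{1/2}$.

**Proposition 3.5** For admissible $M$ we have $\omega_1\le M^{-k}$.

*Proof* By Lemma 3.2 (i), $\langle\mathcal BF\rangle_N\le\langle P_1Q^nF\rangle_N$. We apply (3.3) with $w=M/K+(|x|-n^2)_+$. The probability of failure is at most $C_pn^6M^{3-p}+o(1)$.

By (3.1), the second summand of $w$ changes $Q^nF$ by at most $CC_1^ne^{-n^2/2}$. By Lemma 3.2 (ii), $\mathbf E\,Q^nF(\Psi_1+M/K)\le\langle Q^{n-1}F\rangle_M$. The result follows from Proposition 3.4 on taking $p$ large. $\square$

**Proposition 3.6** Let $M\ge\chi$ and $j\ge1$. If $\omega_j\le\omega\le\frac12$, then
$$\omega_{2j+1}\le Cn^4\big(\log\tfrac1\omega\big)^4\omega^2 .$$

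*Proof* Fix $F\in\mathcal F$. Put $u=P_1Q^n\mathcal B^jF$ and $U=Q^nu$, so that $\mathcal B^{2j+1}F=\mathcal B^jU$ and $\langle U\rangle=\langle F\rangle$. Let $\tilde u$ be the truncation of $u$ to the interval $[\langle F\rangle-\omega,\langle F\rangle+\omega]$.

*Step 1: $u-\tilde u\to0$ in $L^2(\mu)$.* Start $\Phi$ and $\Psi$ from independent samples of $\mu$, with the same noise. Given $\alpha>0$, (3.3) provides a constant $N'$ such that $|\Phi_1-\Psi_1|\le N'$ with probability at least $1-\alpha^2$ for small $\varepsilon$. Thus, for $\Phi_0$ outside a set of measure $\alpha$, this event has conditional probability at least $1-\alpha$.

The field $\Psi_1$ has law $\mu$ and is independent of $\Phi_0$. For such $\Phi_0$, Lemma 3.2 therefore gives
$$u(\Phi_0)\le\langle\mathcal B^jF\rangle_{KN'}+\alpha\le\langle F\rangle+\omega+\alpha+o(1).$$
The lower bound is symmetric. As $\alpha$ is arbitrary and $u$ is bounded, the claim follows.

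Let $\tilde U=Q^n\tilde u$. We apply Proposition 3.1 (iii) to $Q^{n-1}(u-\tilde u)$. It shows that $(U-\tilde U)(\psi+D)\to0$ in probability whenever $\psi\sim\mu$ and $\|D\|_2$ is bounded as $\varepsilon\to0$, even if $D$ depends on $\psi$. By Proposition 3.1 (iv),
$$|\tilde U(\phi)-\tilde U(\phi')|\le C\omega\min\{1,\|\phi-\phi'\|_1\}. \tag{3.5}$$

*Step 2: a coupling.* Fix $N\ge0$. We have $\mu\preceq\mu_N\mathcal B^{j-1}Q^n\preceq\mu_N$. Take an ordered coupling of these three measures. Run (2.1) for unit time with a common noise, and then apply $n$ common random maps $\Theta$.

The first two components become fields $\psi\le\psi+D$ with laws $\mu$ and $\mu_N\mathcal B^j$. We apply (3.3) to the first and third components, with $w=\omega^{-1}(1+|x|)$ and $p=4$. Together with Proposition 3.1 (i), this shows that outside an event of probability $C\omega^4+o(1)$,
$$0\le D\le w':=C_1^n\omega^{-1}(1+|x|).$$

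*Step 3: splitting.* Let $B$ be the ball of radius $\ell=C\chi^2(n+\log\frac1\omega)$ around the origin. When $D\le w'$,
$$U(\psi+D)-U(\psi)\le\big[U(\psi+D)-U(\psi+D1_{B^c})\big]+\big[U(\psi+w'1_{B^c})-U(\psi)\big].$$
In the first bracket we may replace $U$ by $\tilde U$, at a cost $o(1)$ in expectation. By (3.5) and (3.4), its contribution is then at most $C\ell^3(\chi\log\frac1\omega)^{1/2}\omega^2+o(1)$.

By Lemma 3.2 (iii) and Lemma 2.4, the mean of the second bracket is at most
$$K(f,G*(w'1_{B^c}))\le C\chi\theta^{-1}C_1^n\omega^{-1}e^{-\theta\ell/2}\le\omega^2,$$
provided the constant in $\ell$ is large enough. Since $\chi^7\le n$, the result follows. $\square$

### 3.4 Proof of the main result

*Proof of Theorem 1.1* Take $k=100A$ and $M=\lceil C\chi\rceil$, with $C$ so large that Proposition 3.5 applies when $L\ge M^3$. Define $j_i=2^{i+1}-1$ and
$$x_0=k\log M,\qquad x_{i+1}=2x_i-\log(Cn^4)-4\log x_i .$$
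By induction,
$$x_0\ge2^{-i}x_i\ge x_0-\log(Cn^4)-4\log(2x_0)\ge x_0/2 .$$
Propositions 3.5 and 3.6 therefore give $\omega_{j_i}\le e^{-x_i}\le e^{-j_i}$.

We next show that for $j=j_i$, uniformly over all measurable $u$ with $0\le u\le1$,
$$\|\mathcal B^{j+2}u-\langle u\rangle\|_{L^1(\mu)}\le CL^3\sqrt{\chi j}\,e^{-j}+o(1). \tag{3.6}$$
Run the chain $\mathcal B^{j+1}$ from two independent samples of $\mu$, with common randomness, and call the final states $\phi$ and $\psi$. The left side of (3.6) is at most $\mathbf E|\mathcal Bu(\phi)-\mathcal Bu(\psi)|$. By Proposition 3.1 (iv), this is at most $C\,\mathbf E\min\{1,\|\phi-\psi\|_1\}$.

Just after the first application of $P_1$, the two states differ by at most a constant $N'$, outside an event of probability $e^{-j}$. This follows from (3.3). From that moment, run two further copies, started from the second state plus and minus $N'$. Their final states satisfy $\phi^-\le\psi\le\phi^+$. Outside the exceptional event, also $\phi^-\le\phi\le\phi^+$.

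By Lemma 3.2, the law of $\phi^+$ is dominated by $\mu_{KN'}\mathcal B^j$, and the law of $\phi^-$ dominates $\mu_{-KN'}\mathcal B^j$. Summing (3.4) and its mirror image over all cubes gives (3.6).

The operator $\mathcal B$ is self-adjoint on $L^2(\mu)$, and $0\le\mathcal B\le1$. Let $\pi(u)$ be the mass which the spectral measure of $u-\langle u\rangle$ gives to $[e^{-1/4},1]$. Then $\pi(u)e^{-(j+2)/2}$ is at most the left side of (3.6). Letting $\varepsilon\to0$ and then $j\to\infty$, we find that $\sup_u\pi(u)=o(1)$. Hence
$$\mathrm{Var}_\mu(u)\le C\langle u(1-\mathcal B)u\rangle+o(1)\,\mathrm{osc}(u)^2 .$$
By Proposition 3.1 (iii) and (ii),
$$\langle u(1-\mathcal B)u\rangle\le\langle u(1-Q^{2n})u\rangle+\mathcal E(Q^nu)\le(2n+K)\mathcal D(u)\le Cn\,\mathcal E(u).$$
We have thus proved the weak Poincaré inequality
$$\mathrm{Var}_\mu(u)\le Cn\,\mathcal E(u)+o(1)\,\mathrm{osc}(u)^2. \tag{3.7}$$

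To remove the error term, let $\gamma_\varepsilon$ be the spectral gap of (2.1) and $u$ a normalised eigenfunction. We may assume that $\gamma_\varepsilon\le1$. By [BD24a, Theorem 1.1 (i)] and (2.2), $\mu$ satisfies a log-Sobolev inequality with a constant independent of $\varepsilon$. So $\langle u^2\log u^2\rangle$ is bounded as $\varepsilon\to0$.

Consequently there is a truncation $u'$ of $u$, at a level independent of $\varepsilon$, with $\mathrm{Var}_\mu(u')\ge\frac14$. It satisfies $\mathcal E(u')\le\gamma_\varepsilon$. Now (3.7) gives $\gamma_\varepsilon^{-1}\le Cn$ for small $\varepsilon$. Since $n\le M^{4A+2}$, this is the lattice statement with $\zeta=4A+2$.

For bounded continuous cylinder functions $u$, we have $\mathrm{Var}(P_tu)=\mathrm{Cov}(u(\Phi_0),u(\Phi_{2t}))$ with $\Phi$ stationary. This quantity converges as $\varepsilon\to0$ by Theorem 2.1 (i). Such functions are dense in $L^2(\nu_L)$, so $\tau_L\le Cn$.

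For the lower bound take $u=\phi(1)$, for which $\mathrm{Var}_\mu(u)=L^3\int G$ and $\mathcal E(u)=L^3$. By Jensen's inequality, $\mathrm{Var}_\mu(P_tu)\ge e^{-2t/\int G}\,\mathrm{Var}_\mu(u)$. We pass to the limit using (2.4). $\square$

## 4 Decay of time correlations in equilibrium

In this section we prove Theorem 3.3. The field $h$ is a constant with $|h|\le M$, so $\mu_h$ is translation invariant. We omit the index $h$ from $Q$, $\mathcal D$ and $\mathcal E$, and $\|\cdot\|$ is the norm of $L^2(\mu_h)$. Let $T_a$ denote translation by $a$ in the first coordinate. We choose
$$B_0=8(C_0+10),\qquad t=M^{-B_0},\qquad\delta\in[t^2/2,t^2]\text{ dyadic},\qquad\ell=M^3/4,$$
and take $\varepsilon\le\delta$.

The first lemma shows that a field and a small translate of it become close in the uniform norm after a short time.

**Lemma 4.1** There is a coupling of two stationary solutions $\Phi,\Phi'$ of (2.1) on $[1,\infty)$, with $\Phi'_1=T_\delta\Phi_1$, such that the event
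$$\Omega=\big\{|\Phi'_{1+t}(x)-\Phi_{1+t}(x)|\le\ell^{-3}(1+|x|)\text{ for all }x\big\}$$
satisfies $\mathbf P(\Omega^c)\le C_pM^{-p}+o(1)$ for every $p\ge4$.

*Proof* Let $\Phi$ and $X$ be as in Theorem 2.1, with $N=h$. Start $(\Phi',X')$ at time $1$ from $(T_\delta\Phi_1,T_\delta X_1)$, and drive it by the same noise as $(\Phi,X)$. By translation invariance the two pairs have the same law on $[1,\infty)$. With $v'=\Phi'-X'$,
$$\Phi'_{1+t}-\Phi_{1+t}=(v'_{1+t}-v'_1)+(T_\delta v_1-v_1)+(v_1-v_{1+t})+e^{t(\Delta-1)}(T_\delta X_1-X_1).$$

Consider the supremum of each term over a cube. For the continuum limits of the first three terms, Theorem 2.1 (ii) bounds its $L^p$-norm by
$$C_pM^{C_0}(t^{1/8}+\delta^{1/4})\le C_pM^{-10}.$$
The last term is Gaussian. Since $X_1$ has local $C^{-1}$ norms with bounded moments, the heat kernel estimates give the bound $C_p\delta t^{-1}\le C_pM^{-10}$ for it.

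By Markov's inequality and a sum over the cubes,
$$\mathbf P(\Omega^c)\le C_p(\ell^3M^{-10})^p\sum_{x\in\mathbb Z^3}(1+|x|)^{-p}+o(1).$$
As $\ell^3\le M^9$, the lemma follows. $\square$

Fix $F\in\mathcal F$ and $l\ge0$. Put $u=Q^lF$ and $U=Qu$. The next lemma bounds the cost of one step along the path of translations.

**Lemma 4.2** For admissible $M$,
$$\|U\circ T_\delta-U\|^2\le C\mathcal D(u)+M^{-k}+o(1),$$
uniformly in $F$ and $l$.

*Proof* Use the coupling of Lemma 4.1, and write $\phi=\Phi_{1+t}$ and $\phi'=\Phi'_{1+t}$. By reversibility and Proposition 3.1 (iii),
$$\mathbf E|U(\phi)-U(\Phi_1)|^2\le2t\,\mathcal E(U)\le2K\mathcal D(u).$$
The same bound holds for $U(\phi')-U(T_\delta\Phi_1)$. It remains to compare $U(\phi)$ with $U(\phi')$.

Write $\phi'-\phi=D_1+D_2$, where $D_1$ is the restriction to $\{|x|\le\ell\}$. On $\Omega$ we have $\|D_1\|_2\le1$ and $|D_2|\le w:=|x|1_{|x|>\ell}$. Since $\phi+D_1=\phi'-D_2$ and $U$ is increasing, Proposition 3.1 (iii) gives, on $\Omega$,
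$$|U(\phi')-U(\phi)|\le C\sigma_u(\phi)+\big[U(\phi'+w)-U(\phi'-w)\big].$$
Both $\phi$ and $\phi'$ have law $\mu_h$. The first term therefore has second moment at most $C\mathcal D(u)$. The bracket lies in $[0,1]$. By Lemma 3.2 (iii) and Lemma 2.4, its mean is at most
$$2K(f,G*w)\le C\chi\theta^{-1}e^{-\theta\ell/2}\le Ce^{-M}.$$
Here we used that $\theta\ell=cM^3/4\chi^2$, which is a large multiple of $M$. Finally, $\Omega^c$ contributes at most $\mathbf P(\Omega^c)$, because $0\le U\le1$. $\square$

*Proof of Theorem 3.3* Let $a=\lceil\ell\rceil$, so that $a\le L/2$ and $a$ is a multiple of $\delta$. Put $V_l=\mathrm{Var}_{\mu_h}(Q^lF)$. By translation invariance,
$$V_{l+1}=\tfrac12\|U\circ T_a-U\|^2+\mathrm{Cov}(U,U\circ T_a),\qquad\|U\circ T_a-U\|\le\frac a\delta\,\|U\circ T_\delta-U\|. \tag{4.1}$$

We first bound the covariance. Let $f_a$ be the translate of $f$ for which $(T_a\phi)(f)=\phi(f_a)$. The operator $Q$ is self-adjoint and commutes with translations. By the FKG inequality,
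$$\mathrm{Cov}(U,U\circ T_a)=\mathrm{Cov}(Q^{2l+2}F,F\circ T_a)\le\mathrm{Cov}(Q^{2l+2}F,\phi(f_a)).$$
By Lemma 3.2 (i) and (2.3), for $s\ge0$,
$$\langle Q^{2l+2}F\rangle_{h+sf_a}\le\langle F\rangle_{h+sf_a}\le\langle F\rangle_h+s(f,G*f_a),$$
with equality at $s=0$. Differentiating at $s=0$ shows that the covariance is at most $(f,G*f_a)$. By Lemma 2.4 this is at most $Ce^{-M}$.

Since $0\le Q\le1$, we have $\mathcal D(Q^lF)\le V_l-V_{l+1}$. Set $A=4B_0+8$. Then $C(a/\delta)^2\le M^{A-1}$ for large $M$. We insert Lemma 4.2, with $k+2A$ in place of $k$, into (4.1). For small $\varepsilon$ this gives, uniformly in $l$ and $F$,
$$V_{l+1}\le M^{A-1}(V_l-V_{l+1})+\tfrac12M^{-k}.$$
Equivalently,
$$V_{l+1}-\tfrac12M^{-k}\le\frac{M^{A-1}}{1+M^{A-1}}\Big(V_l-\tfrac12M^{-k}\Big).$$
As $V_0\le1$, after $m=M^A$ iterations we obtain $V_m\le\frac12M^{-k}+e^{-M/2}\le M^{-k}$. $\square$

## Appendix. Proofs of Lemmas 2.3 and 2.4

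*Proof of Lemma 2.3* We follow the continuity argument of [BFS83b], with an exponential weight. Similar unweighted bounds appear in [BD24a].

Consider first a lattice torus of mesh at most $1$ and side at least $1$. Let $\mathsf C$ be the kernel of $(1-\Delta)^{-1}$. Let $S$ be the two-point function, in zero field, of the model with potential
$$\tfrac\lambda4\phi^4+\tfrac12\Big(1-3\lambda\mathsf C(0)+6\lambda^2\int\mathsf C^3\Big)\phi^2 .$$
Put $E=S-\mathsf C$ and $R=(1-\Delta)E$. The skeleton inequalities [BFS83a, BFS83b] state that
$$0\le\langle\phi_0\phi_x^3\rangle-3S(0)S(x)+6\lambda(S^3*S)(x)\le54\lambda^2(Z*S)(x),\qquad Z=S\cdot(S^2*S^2).$$
Together with integration by parts in $\phi_x$, they give
$$R=-3\lambda E(0)S+6\lambda^2(S^3-\mathsf C^3)*S+6\lambda^2\,\Sigma*S-R',\qquad0\le R'\le54\lambda^3Z*S, \tag{A.1}$$
where $\Sigma=\mathsf C^3-(\int\mathsf C^3)\delta_0$.

For some universal $b>0$, the kernel $\mathsf C$ and its lattice gradient are bounded by $C|x|^{-1}e^{-2b|x|}$ and $C|x|^{-2}e^{-2b|x|}$, with $|x|$ cut off at the mesh. In this paragraph and the next, $\|\cdot\|_p$ is the $L^p$-norm with weight $e^{b|x|}$. The inequalities of Young and Hölder hold for these norms. We have $\|\mathsf C\|_p\le C$ for $1\le p\le8/3$. For $p=1,2$ we also have $\|\mathsf C(\cdot-y)-\mathsf C\|_p\le C|y|^{1/2}e^{b|y|}$, and hence $\|\Sigma*\mathsf C\|_p\le C$.

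Let $\beta=\|R\|_1+\|R\|_2$. Since $E=\mathsf C*R$, we have $\|E\|_1+\|E\|_\infty\le C\beta$. Hence $\|S\|_p\le C(1+\beta)$ for $1\le p\le8/3$. Furthermore, for $p=1,2$,
$$\|S^3-\mathsf C^3\|_1\le C(1+\beta)^3,\qquad\|\Sigma*S\|_p\le C(1+\beta),\qquad\|Z\|_1\le\|S\|_2\|S\|_{8/3}^4\le C(1+\beta)^5 .$$
For $\lambda\le1$, (A.1) therefore gives
$$\beta\le C\lambda\beta(1+\beta)+C\lambda^2(1+\beta)^6.$$
The lattice is finite, so $\beta$ is continuous in $\lambda$, and it vanishes at $\lambda=0$. It follows that $\beta\le C\lambda^2$ for all $\lambda$ below a universal constant.

We now return to $\mathbb T_\varepsilon$ and to coupling constant $1$. Let $q$ be large with $q\varepsilon\le1$. Let $S^{(q)}$ be the two-point function for the potential $\frac14\phi^4+\frac12b_q\phi^2$, where $b_q=q^2-3C_{q^2}(0)+6\int C_{q^2}^3$. The rescaling $\phi(x)=\sqrt q\,\tilde\phi(qx)$ leads to the previous model with $\lambda=1/q$. Hence
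$$\int e^{|x|}\,|S^{(q)}-C_{q^2}|\le Cq^{-4}.$$
Also $b_q\le q^2+a_\varepsilon+Cq$.

Given a large $t$, choose $q^2=t-C'\sqrt t$ with $C'=C'(r_0)$ large. If $q\varepsilon\le1$, then $b_q\le r+t+a_\varepsilon$, and Proposition 2.2 (c) gives $S_t\le S^{(q)}$. If $q\varepsilon>1$, then $|a_\varepsilon|\le C/\varepsilon\le C\sqrt t$. In that case we drop the quartic term and obtain $S_t\le C_{q^2}$.

Finally, $C_{q^2}=C_t+C'\sqrt t\,C_t*C_{q^2}$. The bound $\int e^{|x|}C_s\le C/s$ for large $s$ follows from the Laplace transform of the simple random walk. This proves the lemma. $\square$

*Proof of Lemma 2.4* The argument is a variant of Simon's finite-size criterion [Sim80], with a region of large mass in place of a boundary.

Let $G_V$ be the two-point function in zero field with an additional site-dependent mass $V\ge0$. Newman's Gaussian inequality [New75] states that, in zero field, $\langle\phi_xF\rangle\le\int\langle\phi_x\phi_y\rangle\langle\nabla_yF\rangle dy$ for every power series $F$ with non-negative coefficients. Applying it to $F=\phi_{x'}\exp(\frac12\int(V-V')\phi^2)$, we get for $V\ge V'$
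$$G_{V'}(x,x')\le G_V(x,x')+\int G_V(x,y)(V-V')(y)G_{V'}(y,x')\,dy. \tag{A.2}$$

Let $d=\log(C'\chi)$, where $C'$ is a large constant. Since $\int G\le\chi$, there is $\ell$ with $d\le\ell\le C\chi d$ such that
$$eK\int_{\ell<|x|\le\ell+d}G\le\tfrac14 .$$
Put $V=K1_{|x|>\ell}$, $H=G_V(0,\cdot)$ and $\theta_0=(\ell+d)^{-1}$. By Proposition 2.2 (c), $H\le G$.

We apply (A.2) to the pair $K\ge V$ and obtain $H\le S_K+KS_K*(H1_{|x|\le\ell})$. By Lemma 2.3, $\int e^{|x|-\ell}H\le C\chi$. For $C'$ large it follows that
$$K\int_{|x|>\ell+d}e^{\theta_0|x|}H\le Ce^{-d}\chi\le\tfrac14 .$$
Consequently $\int e^{\theta_0|x|}VH\le\frac12$ and $\int e^{\theta_0|x|}H\le C\chi$.

Now (A.2) for the pair $V\ge0$ reads $G\le H+(VH)*G$. The weight $e^{\theta_0|x|}$ is submultiplicative, so
$$\int e^{\theta_0|x|}G\le C\chi+\tfrac12\int e^{\theta_0|x|}G .$$
Since $\theta_0^{-1}\le C\chi\log\chi\le C\chi^2$, the lemma follows. $\square$
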